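\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sP}{{\mathscr P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\covol}{covol}

\title[The integral Hasse principle over a polynomial ring]{On the integral Hasse principle for\\ quadratic forms over $\Z[t]$}
\author{Claude}
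\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local-global principle for the representation of a polynomial by a quadratic form of large rank over~$\Z[t]$. The required rank does not depend on the degrees of the coefficients. The form is allowed to be definite on a compact subset of the real line of capacity less than~$1$. The only arithmetic condition is then imposed at the finitely many algebraic integers all of whose conjugates lie in this subset.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let~$q$ be a quadratic form with coefficients in a commutative ring~$A$ and let $f\in A$.

When $A=\Z$, the solubility of $q(x)=f$ is governed by a theorem of Siegel, Eichler and Kneser: an indefinite form of rank at least~$4$ represents every nonzero integer that it represents over each~$\Z_p$ (see~\cite[Ch.~9]{cassels}). For definite forms this fails, however large the rank. The theory extends to the rings of integers of global fields. We are concerned here with the first arithmetic ring of dimension~$2$.

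\begin{question}
\label{q:main}
Let~$q$ be a quadratic form of large rank over~$\Z[t]$ and let $f\in\Z[t]$. When do real conditions and congruence conditions ensure that $q(x)=f$ has a solution over~$\Z[t]$?
\end{question}

Such a form has a real specialisation~$q_\tau$ for each $\tau\in\R$, which may be definite for some~$\tau$ and indefinite for others. One must therefore decide what should replace the indefiniteness hypothesis. Our answer involves logarithmic capacity (an interval of length~$l$ has capacity~$l/4$).

If $E\subset\R$ is compact of capacity less than~$1$, only finitely many algebraic integers have all of their conjugates in~$E$, by a theorem of Fekete~\cite{fekete}. We write $u_E\in\Z[t]$ for the product of their distinct minimal polynomials, with $u_E=1$ if there are none. The \emph{rank} of a quadratic form~$q$ over a field will mean the rank of its polar form $b(x,y)=q(x+y)-q(x)-q(y)$. Over~$\R$, we denote by~$\ind^+$ and~$\ind^-$ the numbers of positive and of negative eigenvalues. A solution~$x$ of $q(x)=f$ over a ring is \emph{primitive} if the linear form $b(x,-)$ is surjective.

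\begin{thm}
\label{th:main}
Let~$q$ be a quadratic form on~$\Z[t]^N$ whose rank modulo every maximal ideal of~$\Z[t]$ is at least~$300$. Let $f\in\Z[t]$. Let $E\subset\R$ be a compact subset of capacity less than~$1$. Assume that
\begin{enumerate}
\item[(i)] $\ind^+(q_\tau)\geq300$ and $\ind^-(q_\tau)\geq300$ for every $\tau\in\R\setminus E$;
\item[(ii)] $\ind^+(f(\tau)q_\tau)\geq300$ for every $\tau\in E$;
\item[(iii)] the equation $q(x)=f$ has a primitive solution over $\Z[t]/(u_E)$.
\end{enumerate}
Then there exists $x\in\Z[t]^N$ such that $q(x)=f$.
\end{thm}

Three features of this statement should be noted:
\begin{enumerate}
\item the bound on the rank depends neither on~$f$ nor on the degrees of the coefficients of~$q$;
\smallskip
\item the form need not be diagonal or unimodular, and it may be anisotropic even over~$\R(t)$;
\smallskip
\item condition~(iii) concerns a single finite $\Z$-algebra, and is empty when $u_E=1$.
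\end{enumerate}

We have not tried to optimise the constant~$300$. We leave Question~\ref{q:main} open when the locus where~(i) fails is unbounded or has capacity at least~$1$, and when the only solutions modulo~$u_E$ are imprimitive. A finite union of intervals of capacity greater than~$1$ contains infinitely many full sets of conjugate algebraic integers (Robinson~\cite{robinson}), so that~(iii) would then have to be replaced with infinitely many conditions.

Here is a concrete case. No algebraic integer has all of its conjugates in the open interval $(0,1)$, as one sees by taking the norm. Theorem~\ref{th:main} therefore yields a Positivstellensatz over~$\Z$ in which sums of squares are replaced with the values of any fixed even unimodular lattice of large rank.

\begin{cor}
\label{cor:pos}
Let~$q_0$ be a positive definite quadratic form over~$\Z$, of rank at least~$300$, whose polar form is unimodular. Let $g_1,\dots,g_k\in\Z[t]$. Assume that the set $E=\{\tau\in\R:g_1(\tau)\geq0,\dots,g_k(\tau)\geq0\}$ is contained in $(0,1)$. Then every $f\in\Z[t]$ which is positive on~$E$ can be written as
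\[
f=q_0(x_0)+g_1q_0(x_1)+\dots+g_kq_0(x_k)
\]
for some vectors $x_0,\dots,x_k$ with entries in~$\Z[t]$.
\end{cor}

For instance, let~$q_0$ be half the square of the length on the sum of thirteen copies of the Leech lattice, so that~$q_0$ does not represent~$1$ over~$\Z$. Each of the equations
\[
q_0(x)+(3t-1)(2-3t)\,q_0(y)=1,\qquad q_0(x)+(1-4t^2)\,q_0(y)=1
\]
is soluble over~$\R[t]$ and over every~$\Z_p[t]$. The first is soluble over~$\Z[t]$, by Corollary~\ref{cor:pos}. The second is not, since it has no integer solution at $t=0$. Thus~(iii) cannot be omitted from Theorem~\ref{th:main}.

\bigskip
Earlier results on these questions mostly concern forms with constant coefficients, or rings of dimension~$1$. Pourchet~\cite{pourchet} proved that every nonnegative polynomial of~$\Q[t]$ is a sum of five squares in~$\Q[t]$. Benoist~\cite{benoist} established a representation theorem for constant forms of rank at least~$5$ over the function field of a curve over a number field. Integral Hasse principles on affine curves over a field are studied in~\cite{hlt}. Over~$\Z[t]$, Choi, Dai, Lam and Reznick~\cite{cdlr} showed that sums of squares have unbounded length. For forms with nonconstant coefficients over function fields of curves over totally imaginary number fields, Lieblich, Parimala and Suresh~\cite{lps} obtained isotropy in large rank from a conjecture of Colliot-Th\'el\`ene on zero-cycles. We know of no previous local-global principle over~$\Z[t]$ which applies to general anisotropic forms.

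Once the degree~$d$ of the unknown~$x$ is fixed, the equation $q(x)=f$ becomes a system of $R\approx2d$ quadratic equations in $n\approx Nd$ integer variables. This is how Leep~\cite{leep} deduced his theorem on $p$-adic function fields from the work of Heath-Brown~\cite{hb}. Over~$\Z$, Birch's theorem~\cite{birch} requires~$n$ to grow quadratically with~$R$. For smooth complete intersections, Rydin Myerson~\cite{rm} reached $n\geq9R$, and Kim and Yeon~\cite{ky} recently reached $n\geq4R+1$. These theorems do not cover our systems. Indeed, evaluation at a value of~$t$ produces a linear combination of the~$R$ forms whose rank is at most~$N$, whatever~$d$ may be. We prove a version of the circle method which tolerates such combinations. It rests on the height functions on lattices of Eskin, Margulis and Mozes~\cite{emm}, which were applied to quadratic exponential sums in~\cite{bghm}, and on a contraction argument of the kind used in~\cite{kklm}.

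A second difficulty is that the circle method only represents large multiples of a given polynomial. If~$q$ is definite on an interval, the real solutions of $q(x)=f$ of degree at most~$d$ form a bounded set, and there is no parameter left to grow. We get around this as follows. The capacity hypothesis allows us to construct an integral vector~$z$ with $q(z)=(1-B)f$, where~$B$ is divisible by~$3$ and nonnegative on~$E$. The circle method then produces a vector~$y$ orthogonal to~$z$, with entries in~$\Z[1/3][t]$, such that $q(y)=Bf$. Finally, we rotate the solution $z+y$ in the plane spanned by~$z$ and~$y$ until its denominator disappears. Clearing denominators by means of Chebyshev polynomials of highly divisible order is an idea which goes back to Robinson~\cite{robinson}.

\bigskip
We establish the required form of the circle method in~\S\ref{sec:systems} and apply it to the representation of large multiples in~\S\ref{sec:multiples}. In~\S\ref{sec:congruences}, which is independent of these two sections, we show how to extend a solution modulo a polynomial to a solution modulo a multiple of it. Theorem~\ref{th:main} is proved in~\S\ref{sec:proof}.

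\bigskip
\emph{Notation and conventions.}
We write~$\sP_D$ for the space of polynomials in~$t$ of degree at most~$D$ over the field under consideration, and identify it with $H^0(\PP^1,\sO(D))$. The value at~$\infty$ of an element of~$\sP_D$ is its coefficient of~$t^D$.

A \emph{quadratic bundle} is a vector bundle~$\sE$ on~$\PP^1$ endowed with a quadratic map $q:\sE\to\sO(e)$, for some $e\geq0$. It induces quadratic maps $H^0(\sE(d))\to\sP_{2d+e}$, and a quadratic form~$q_\tau$ on the fibre at each point~$\tau$.

Restricting a quadratic form to a subspace of codimension~$k$ lowers its rank by at most~$2k$, and lowers each of~$\ind^+$ and~$\ind^-$ by at most~$k$. We shall use this without comment. It applies in particular at every point to the subbundle of~$\sE$ whose generic fibre is the orthogonal of~$k$ given rational sections.

\section{Systems of quadratic forms with members of small rank}
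\label{sec:systems}

Let $Q=(Q_1,\dots,Q_R)$ be a system of quadratic forms in~$n$ variables with integer coefficients. We denote by~$H(\beta)$ the Hessian matrix of $\beta_1Q_1+\dots+\beta_RQ_R$. A solution~$x$ of $Q(x)=\nu$ over a field is \emph{nonsingular} if the differential of~$Q$ at~$x$ is surjective. A solution over~$\Z_p$ is nonsingular if it is so over~$\Q_p$. This section is devoted to the following theorem.

\begin{thm}
\label{th:circle}
Assume that
\begin{enumerate}
\item[$(\ast)$] every nonzero linear subspace $\Lambda\subseteq\CC^R$ contains a vector~$\beta$ such that $\rk H(\beta)>4\dim\Lambda$.
\end{enumerate}
Let $\nu\in\Z^R$. Assume that $Q(x)=\nu$ has a nonsingular real solution, and that $Q(x)=\lambda\nu$ has a nonsingular solution in~$\Z_p^n$ for every prime~$p$ and every $\lambda\in\Z_p$. Then $k\nu\in Q(\Z^n)$ for every large enough integer~$k$.
\end{thm}

\subsection{A mean value estimate}

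For $P\geq1$ and $\alpha\in\R^R$, let
\[
N(\alpha)=\#\{x\in\Z^n:|x|\leq P,\ \|H(\alpha)x\|\leq1/P\},
\]
where~$|\cdot|$ is the maximum norm and~$\|\cdot\|$ is the distance to~$\Z^n$.

\begin{prop}
\label{prop:mean}
Under~$(\ast)$, there exists $s\in(0,1/2)$ such that for every $\varepsilon>0$,
\[
\int_{[0,1]^R}\big(P^{-n}N(\alpha)\big)^s\,d\alpha\ll_{Q,\varepsilon}P^{-2R+\varepsilon}.
\]
\end{prop}

\begin{proof}
Dimensions and ranks take finitely many values. Hence there exists $\kappa\in(0,1/4)$ with the following property: a linear subspace on which $\rk H\leq c$ has dimension at most~$\kappa c$. The subspaces which violate this property are parametrised by closed subschemes of Grassmannians over~$\Z$ with no complex point. The property therefore also holds over~$\overline{\F}_p$ for all large~$p$. We fix such a prime~$p$ and set $s=2\kappa$.

For $l\geq0$ and $\beta\in\Z^R$, consider the lattice
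\[
L_l(\beta)=\{(x,y)\in\Z^n\times\Z^n:y\equiv H(\beta)x \bmod p^l\}.
\]
For a subspace $W\subseteq\Q^{2n}$ of dimension~$j$, let
\[
h_l(\beta,W)=\frac{\omega^{j(2n-j)}\,p^{l(j-n)/2}}{\covol(W\cap L_l(\beta))},\qquad\text{where }\omega=p^{-n-1}.
\]
The zero lattice has covolume~$1$. Let $h_l(\beta)=\max_Wh_l(\beta,W)$. This depends only on~$\beta$ modulo~$p^l$, and $h_0=1$. In the next two lemmas, we fix~$l$ and~$\beta$ and let~$\gamma$ range over $\{0,\dots,p-1\}^R$.

\begin{lem}
\label{lem:contract}
For every~$W$ and~$\gamma$, the ratio $h_{l+1}(\beta+p^l\gamma,W)/h_l(\beta,W)$ belongs to $[p^{-n},1]$. Moreover, for a constant~$C$ depending only on~$n$ and~$R$,
\[
\sum_\gamma h_{l+1}(\beta+p^l\gamma,W)^s\leq C\,h_l(\beta,W)^s.
\]
\end{lem}

\begin{proof}
The coordinates~$x$ and $z=p^{-l}(y-H(\beta)x)$ identify~$L_l(\beta)$ with~$\Z^{2n}$. The sublattice $L_{l+1}(\beta+p^l\gamma)$ is then defined by $z\equiv H(\gamma)x\bmod p$. Let $\overline W\subseteq\F_p^{2n}$ be the reduction of $W\cap L_l(\beta)$; it has dimension~$j$. Let~$a$ be the rank of the linear map
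\[
\varphi_\gamma:\overline W\to\F_p^n,\qquad(x,z)\mapsto z-H(\gamma)x.
\]
Passing to level $l+1$ multiplies the covolume by~$p^a$. The ratio in the statement is therefore~$p^{-c/2}$, where
\[
c=(n-j+a)+a.
\]
The kernel of~$\varphi_\gamma$ projects isomorphically, by $(x,z)\mapsto x$, onto a subspace~$U$ of codimension $n-j+a$. Both summands of~$c$ thus lie between~$0$ and~$n$, which proves the first assertion.

Now fix~$a$. Let~$X_a$ be the locally closed subscheme of affine $R$-space over~$\F_p$ on which~$\varphi_\gamma$ has rank~$a$. A tangent vector~$\gamma'$ to~$X_a$ at a geometric point~$\gamma$ satisfies $H(\gamma')U\subseteq\mathrm{Im}(\varphi_\gamma)$, by the usual description of the tangent space to a rank stratum. This inclusion forces $\rk H(\gamma')\leq c$. Hence the tangent space has dimension at most~$\kappa c$, and so does~$X_a$.

As~$X_a$ is an open subset of a closed set defined by minors, the sum of the degrees of its irreducible components is bounded in terms of~$n$ and~$R$. It follows that $\#X_a(\F_p)\ll_{n,R}p^{\kappa c}=p^{sc/2}$. Summing over~$a$ completes the proof.
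\end{proof}

\begin{lem}
\label{lem:unique}
For each~$j$, at most one subspace~$W$ of dimension~$j$ satisfies $h_l(\beta,W)\geq p^{-n}h_l(\beta)$.
\end{lem}

\begin{proof}
Suppose that $W\neq W'$ both do. The subspaces $W\cap W'$ and $W+W'$ have dimensions $j-i$ and $j+i$ for some $i\geq1$. The product of the two corresponding covolumes is at most the product of those attached to~$W$ and~$W'$ (see~\cite[Lemma~5.6]{emm}). Therefore
\[
h_l(\beta,W\cap W')\,h_l(\beta,W+W')\geq\omega^{-2i^2}p^{-2n}h_l(\beta)^2>h_l(\beta)^2,
\]
which contradicts the definition of~$h_l(\beta)$.
\end{proof}

If~$W$ achieves the maximum which defines $h_{l+1}(\beta+p^l\gamma)$, the first assertion of Lemma~\ref{lem:contract} shows that $h_l(\beta,W)\geq p^{-n}h_l(\beta)$. By Lemma~\ref{lem:unique}, the subspace~$W$ then belongs to a set of at most $2n+1$ elements which does not depend on~$\gamma$. The second assertion of Lemma~\ref{lem:contract} now gives, by induction on~$l$,
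\begin{equation}
\label{eq:sum}
\sum_{\beta\bmod p^l}h_l(\beta)^s\leq C_1^l,\qquad\text{where }C_1=(2n+1)C.
\end{equation}

Choose~$l$ with $P^2\leq p^l<pP^2$. From now on, implied constants may depend on~$p$. If $|\alpha-p^{-l}\beta|\leq p^{-l}$, every~$x$ counted by~$N(\alpha)$ is the first component of a vector of~$L_l(\beta)$ of length $O(P)$. By Minkowski's second theorem, the number of such vectors is $\ll\max_WP^{\dim W}/\covol(W\cap L_l(\beta))$. Thus $N(\alpha)\ll P^nh_l(\beta)$. In view of~\eqref{eq:sum}, the integral to be estimated is
\[
\ll p^{-lR}C_1^l\ll P^{-2R+2\log C_1/\log p}.
\]
As~$C_1$ does not depend on~$p$, the proposition follows by taking~$p$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{th:circle}}

Write $e(x)=e^{2\pi ix}$ and $\mathfrak B=[-\frac12,\frac12]^n$. Let
\[
S(\alpha)=\sum_{x\in\Z^n\cap P\mathfrak B}e(\alpha\cdot Q(x)),\qquad I(\gamma)=\int_{\mathfrak B}e(\gamma\cdot Q(x))\,dx.
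\]
For $a\in(\Q/\Z)^R$ of order~$r$, let $G(a)=r^{-n}\sum_{x\bmod r}e(a\cdot Q(x))$. Let $\mathfrak M(X)\subseteq(\R/\Z)^R$ be the set of points $a+\theta$ with~$a$ of order at most~$X$ and $|\theta|\leq XP^{-2}$. We use three estimates from~\cite[\S\S2--5]{birch}:
\begin{enumerate}
\item[(a)] $|S(\alpha)|^2\ll P^{n+\varepsilon}N(\alpha)$;
\item[(b)] for each small $\eta>0$, there exists $\delta>0$ such that $S(\alpha)\ll P^{n-\delta}$ outside~$\mathfrak M(P^\eta)$;
\item[(c)] $S(a+\theta)=P^nG(a)I(P^2\theta)+O(P^{n-1}X^2)$ on~$\mathfrak M(X)$, for $X=P^\eta$ and small~$\eta$.
\end{enumerate}
Estimate~(b) requires only that the differential of~$Q$ be surjective at some point, which is the case here.

By~(a) and Proposition~\ref{prop:mean}, the integral of $|P^{-n}S|^{2s}$ is $\ll P^{-2R+\varepsilon}$. As $2s<1$, we deduce from~(b) that for each small $\eta>0$, there exists $\delta>0$ such that
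\begin{equation}
\label{eq:minor}
\int_{\alpha\notin\mathfrak M(P^\eta)}|S(\alpha)|\,d\alpha\ll P^{n-2R-\delta}.
\end{equation}

Fix a small $\eta\leq1/(4R+8)$ and let $X=P^\eta$. For large~$P$, the boxes which make up~$\mathfrak M(X)$ are disjoint, and the error term in~(c) contributes $O(P^{n-2R-1/2})$ to the integral over~$\mathfrak M(X)$. Set
\[
\Sigma(X)=\sum_{\mathrm{ord}(a)\leq X}|G(a)|\int_{|\gamma|\leq X}|I(\gamma)|\,d\gamma.
\]
Applying~(c) on $\mathfrak M(X)\setminus\mathfrak M(X^{1/2})$ and~\eqref{eq:minor} with~$\eta/2$, we find that $\Sigma(X)-\Sigma(X^{1/2})\ll X^{-\delta'}$ for some $\delta'>0$. Hence~$\Sigma$ is bounded. In other words,~$G$ is summable and~$I$ is integrable. The formulas
\[
\mathfrak S(\mu)=\sum_aG(a)e(-a\cdot\mu),\qquad J(\xi)=\int_{\R^R}I(\gamma)e(-\gamma\cdot\xi)\,d\gamma
\]
therefore define continuous functions on~$\widehat\Z^R$ and on~$\R^R$. By~(c) and~\eqref{eq:minor}, we have
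\begin{equation}
\label{eq:count}
\#\{x\in\Z^n\cap P\mathfrak B:Q(x)=\mu\}=P^{n-2R}\big(\mathfrak S(\mu)J(P^{-2}\mu)+o(1)\big)
\end{equation}
uniformly in $\mu\in\Z^R$.

By Fourier inversion,~$J$ is the density of the image by~$Q$ of the Lebesgue measure on~$\mathfrak B$. Similarly,~$\mathfrak S$ is the absolutely convergent product of the continuous densities of the images by~$Q$ of the Haar measures on the~$\Z_p^n$. By the implicit function theorem, each of these densities is positive at any point which has a nonsingular preimage (in the interior of~$\mathfrak B$, in the real case). Thus~$\mathfrak S$ is positive on the compact set~$\widehat\Z\nu$, hence bounded away from~$0$ on it, and $J(T^{-2}\nu)>0$ for a large enough fixed~$T$. We conclude by applying~\eqref{eq:count} with $\mu=k\nu$ and $P=T\sqrt k$.\qed

\section{Representation of large multiples}
\label{sec:multiples}

We now apply Theorem~\ref{th:circle} to quadratic forms over~$\Z[t]$. It will be essential in~\S\ref{sec:proof} that the integer~$m$ below does not depend on~$g$. No capacity hypothesis is needed at this stage.

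\begin{thm}
\label{th:multiples}
Let~$L$ be a submodule of~$\Z[t]^N$ and $q:L\to\Z[t]$ be a quadratic form. Let~$\sE$ be a quadratic bundle on~$\PP^1_\Q$ which extends $(L\otimes\Q,q)$ and on which~$q$ has rank at least~$54$ at every point of~$\PP^1(\CC)$. Let $E\subset\R$ be a compact subset such that $\ind^\pm(q_\tau)\geq8$ for all $\tau\in\PP^1(\R)\setminus E$.

Then there exists an integer $m\geq1$ with the following property. If $g\in m\Z[t]$ satisfies $\ind^+(g(\tau)q_\tau)\geq8$ for all $\tau\in E$, then $kg\in q(L)$ for every large enough integer~$k$.
\end{thm}

We may assume that $g\neq0$. Let $V_d=H^0(\sE(d))\subset L\otimes\Q$. The intersection $V_d\cap L$ is a lattice in~$V_d$. On this lattice, the coefficients of $q(x)\in\sP_{2d+e}$ form a system of $2d+e+1$ integral quadratic forms. A point~$x$ is nonsingular if and only if $b(x,V_d)=\sP_{2d+e}$, after extension of scalars. Theorem~\ref{th:multiples} results from Theorem~\ref{th:circle} and from Lemmas~\ref{lem:rank}, \ref{lem:padic} and~\ref{lem:real} below.

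\subsection{The rank condition}

\begin{lem}
\label{lem:rank}
For large~$d$, this system satisfies~$(\ast)$.
\end{lem}

\begin{proof}
We work over~$\CC$. Let $D=2d+e$ and let~$\beta$ be a nonzero linear form on~$\sP_D$. Let $\rho=\rho(\beta)$ be the least degree of an effective divisor $Z\subset\PP^1$ such that~$\beta$ vanishes on the sections which vanish on~$Z$. The map $\sP_r\to\sP_{D-r}^\vee$ induced by~$\beta$ has a nonzero kernel when $2r>D$. Hence $\rho\leq D/2+1$.

Choose such a divisor~$Z$, trivialise~$\sO(1)$ along it and view~$\beta$ as a linear form on~$\sO_Z$. By the minimality of~$Z$, the kernel of~$\beta$ contains no nonzero ideal. The radical of $\beta\circ b$ on~$\sE|_Z$ is therefore the radical of~$b$. As~$b$ has an invertible minor of size~$54$ at each point of~$Z$, the form $\beta\circ b$ has rank at least~$54\rho$ on~$\sE|_Z$.

The image of~$V_d$ in~$\sE|_Z$ has codimension at most $h^1(\sE(d-\rho))$. For a constant~$C$ independent of~$d$ and~$\beta$, this number vanishes if $\rho\leq d-C$, and it is at most~$C$ in any case since $d-\rho\geq-e/2-1$. For large~$d$, the rank of $\beta\circ b$ on~$V_d$ is thus at least~$9\rho$.

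Finally, the linear forms~$\beta$ with $\rho(\beta)\leq r$ lie in a variety of dimension at most~$2r$, as~$Z$ and the linear form on~$\sO_Z$ each depend on at most~$r$ parameters. A nonzero subspace~$\Lambda$ therefore contains some~$\beta$ with $\rho(\beta)\geq\frac12\dim\Lambda$. Its rank exceeds $4\dim\Lambda$.
\end{proof}

\subsection{Solutions over $\Z_p$}

We shall use Leep's theorem~\cite{leep} that for every prime~$p$, every quadratic form in nine variables over~$\Q_p(t)$ has a nontrivial zero. For odd~$p$, this is due to Parimala and Suresh~\cite{ps}.

\begin{lem}
\label{lem:padic}
There exists $m\geq1$ such that for every $g\in m\Z[t]$, the following holds for all large~$d$. For every prime~$p$ and every $\lambda\in\Z_p$, the equation $q(x)=\lambda g$ has a nonsingular solution in $(V_d\cap L)\otimes\Z_p$.
\end{lem}

\begin{proof}
We first construct pairwise orthogonal vectors $e_i\in V_{\delta_i}\cap L$, for $1\leq i\leq27$, with $\delta_i\geq0$, such that the product of the sections $a_i=q(e_i)\in\sP_{2\delta_i+e}$ has no multiple zero on~$\PP^1$.

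Suppose $e_1,\dots,e_{i-1}$ chosen. On their orthogonal~$\sF$, the form~$q$ has rank at least~$2$ everywhere. At each point, the $1$-jets of sections~$s$ of~$\sF$ for which~$q(s)$ has a multiple zero therefore form a subset of codimension at least~$2$. Choose~$\delta_i$ so large that the global sections of~$\sF(\delta_i)$ generate the $1$-jets at every point. For a general section~$e_i$, the zeros of~$q(e_i)$ are then simple and distinct from those of $a_1\cdots a_{i-1}$. After multiplying~$e_i$ by an integer, we have $e_i\in L$.

Call~$p$ \emph{good} if it is odd and does not divide the discriminant of $a_1\cdots a_{27}$, viewed as a binary form. Let $K=\F_p$ if~$p$ is good and $K=\Q_p$ otherwise. In what follows, \emph{bounded} means bounded independently of~$p$ and~$g$. Only finitely many primes fail to be good, so that boundedness needs to be checked only for good~$p$.

Divide the indices into three groups of nine. For each group, there is a nonzero vector $v=\sum v_ie_i$ with $q(v)=0$, where~$i$ ranges over the group and $v_i\in\sP_{\delta-\delta_i}$ has coefficients in~$K$, for some bounded $\delta\geq0$. When $K=\Q_p$, this is Leep's theorem. When $K=\F_p$, it follows from the Chevalley--Warning theorem, since there are $2\delta+e+1$ equations in $9\delta+O(1)$ unknowns. After lowering~$\delta$, we may assume that the~$v_i$ have no common zero on~$\PP^1$.

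The sections~$a_iv_i$ then have no common zero either. Indeed, at most one~$a_i$ vanishes at any given point. At a common zero, the sum $\sum a_iv_i^2$ would thus have one term with a simple zero and all the others with a multiple zero, which is absurd. The map $b(v,-):\bigoplus\sO(-\delta_i)\to\sO(\delta+e)$ is therefore onto. Its kernel has bounded splitting type, since the degrees of its summands are bounded above and have bounded sum. Hence
\begin{equation}
\label{eq:onto}
b\Big(v,\bigoplus\sP_{d-\delta_i}e_i\Big)=\sP_{d+\delta+e}
\end{equation}
as soon as~$d$ exceeds a bounded quantity.

Let $(v,\delta)$, $(v',\delta')$, $(v'',\delta'')$ be the data attached to the three groups. Set $x_1=t^{d-\delta'}v'+v''$. Then $q(x_1)=0$. By~\eqref{eq:onto}, the differential of~$q$ at~$x_1$, restricted to the variables of the second and third groups, has image
\[
t^{d-\delta'}\sP_{d+\delta'+e}+\sP_{d+\delta''+e}=\sP_{2d+e}.
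\]
Again by~\eqref{eq:onto}, there is a vector~$w$ of bounded degree in the first group with $b(v,w)=1$. Replacing it with $w-q(w)v$, we may assume that $q(w)=0$.

Take~$d$ large in terms of~$\deg(g)$. If~$p$ is good, then $w+\lambda gv+x_1$ is a nonsingular solution modulo~$p$, which lifts by Hensel's lemma. For each of the other primes, choose~$j$ such that the coordinates of~$p^jv$ and~$p^jw$ belong to~$\Z_p[t]$, and require~$m$ to be divisible by~$p^{2j}$. For large~$j'$, the vector $p^jw+p^{-j}\lambda gv+p^{j'}x_1$ is then an integral nonsingular solution.
\end{proof}

\subsection{Real solutions}

Here we use Witt's theorem~\cite{witt}: a nondegenerate quadratic form over~$\R(t)$ in at least three variables is isotropic if it is indefinite at all but finitely many real points.

\begin{lem}
\label{lem:real}
Let $g\neq0$ satisfy $\ind^+(g(\tau)q_\tau)\geq8$ for all $\tau\in E$. For all large~$d$, the equation $q(x)=g$ has a nonsingular solution in $V_d\otimes\R$.
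\end{lem}

\begin{proof}
Choose a real polynomial~$h$, coprime to~$g$, of degree $2r+e>\deg(g)$ for some integer~$r$. After scaling~$h$, the polynomials $a_\pm=g\pm h$ are nonzero and have the sign of~$g$ at every point of~$E$. As elements of~$\sP_{2r+e}$, they have no common zero on~$\PP^1$, and they take opposite values at~$\infty$.

We construct, one after the other, pairwise orthogonal rational sections $y_1,\dots,y_8$ of~$\sE(r)$ over~$\R$, such that $q(y_i)=a_+$ for $i\leq4$ and $q(y_i)=a_-$ for $i\geq5$. Let~$\sF$ be the orthogonal of the sections already chosen and let $a\in\{a_+,a_-\}$ be the value required of the next one. At every real or complex point where $a\neq0$, the fibre of~$\sF$ represents the value of~$a$, since~$\sF$ has corank at most~$7$. By Witt's theorem, the smooth affine quadric $q=a$ in the generic fibre of~$\sF$ has an $\R(t)$-point. It is therefore rational and satisfies weak approximation. By Hensel's lemma, we may thus require the next section to be regular at any given finite set of points where $a\neq0$. We use this freedom to ensure that wherever $a_+\neq0$, one of the pairs $(y_1,y_2)$, $(y_3,y_4)$ is regular. We do the same for~$a_-$ and the last two pairs.

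For $1\leq j\leq4$, let~$c_j$ be a real binary form which clears the poles of~$y_{2j-1}$ and~$y_{2j}$ and has no other zero. Thus $c_jy_{2j-1}$ and $c_jy_{2j}$ belong to $V_{r_j}\otimes\R$ for some~$r_j$. Let $A_j=c_j^2a_\pm\in\sP_{2r_j+e}$ be the value of~$q$ on these two vectors. By construction:
\begin{itemize}
\item the~$A_j$ have no common zero on~$\PP^1(\CC)$;
\item for each $\tau\in\R$, one has $\sum\lambda_jA_j(\tau)=g(\tau)$ for some $\lambda_1,\dots,\lambda_4>0$;
\item one has $\sum\lambda_jA_j(\infty)=0$ for some $\lambda_1,\dots,\lambda_4>0$.
\end{itemize}

The kernel of the surjection $\bigoplus\sO(-2r_j)\to\sO(e)$ defined by the~$A_j$ becomes globally generated after a twist. Hence, for some~$d_1$, there are polynomials~$s_j$ of degree $2(d_1-r_j)$, with positive leading coefficients, such that $\sum A_js_j=0$. Choose $T>0$ such that all~$s_j$ are positive for $|t|\geq T$.

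There also exist polynomials~$\sigma_j$, positive on $[-T-2,T+2]$, such that $\sum A_j\sigma_j=g$. Indeed, positive continuous solutions exist locally, hence on this interval by a partition of unity. Such a solution differs from a polynomial solution by a combination, with continuous coefficients, of a basis of the module of polynomial relations among the~$A_j$. It suffices to approximate these coefficients by polynomials.

For large~$d$, the polynomial
\[
\sigma_j+\Big(\frac t{T+1}\Big)^{2(d-d_1)}s_j
\]
has degree exactly $2(d-r_j)$ and is positive on~$\R$. To see this, note that the second term is small for $|t|\leq T$, is positive for $|t|\geq T$ and dominates the first for $|t|\geq T+2$. Write this polynomial as $\xi_j^2+\eta_j^2$, where $\xi_j+i\eta_j$ has all of its roots in the upper half-plane. Then
\[
x=\sum_{j=1}^4c_j(\xi_jy_{2j-1}+\eta_jy_{2j})\in V_d\otimes\R
\]
satisfies $q(x)=g$. As $\xi_j,\eta_j\in\sP_{d-r_j}$ have no common zero on~$\PP^1$, we have $\xi_j\sP_{d-r_j}+\eta_j\sP_{d-r_j}=\sP_{2(d-r_j)}$. The image of the differential at~$x$ therefore contains $\sum A_j\sP_{2(d-r_j)}$, which is all of~$\sP_{2d+e}$ for large~$d$.
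\end{proof}

\section{Solutions modulo a polynomial}
\label{sec:congruences}

In this section, we fix a finitely generated $\Z[t]$-module~$L$, a quadratic form $q:L\to\Z[t]$ and $f\in\Z[t]$. We say that~$L$ has \emph{local rank at least~$r$} if~$q$ has rank at least~$r$ on $L/\mathfrak mL$ for every maximal ideal~$\mathfrak m$. The same bound then holds over the residue field of every prime ideal. For $h\in\Z[t]$, a \emph{primitive solution modulo~$h$} is an element $x\in L$ such that $q(x)\equiv f$ and $b(x,w)\equiv1$ modulo~$h$, for some $w\in L$.

\begin{prop}
\label{prop:extend}
Assume that~$L$ has local rank at least~$34$. Let $h,h'\in\Z[t]$ be nonzero. Assume that $\ind^\pm(q_\tau)\geq15$ for every real root~$\tau$ of~$h'$ which is not a root of~$h$. If there is a primitive solution modulo~$h$, then there is one modulo~$hh'$.
\end{prop}

The proof relies on the following lemma, which will serve again in~\S\ref{sec:proof}.

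\begin{lem}
\label{lem:few}
If~$L$ has local rank at least~$2k$, then so does some submodule of~$L$ generated by~$6k$ elements.
\end{lem}

\begin{proof}
Over any field, a quadratic form of rank at least~$2k$ restricts to a form of rank~$2k$ on some subspace of dimension~$2k$. By the Chinese remainder theorem, we can therefore find~$2k$ elements of~$L$ whose Gram determinant for~$b$ lies outside any given finite set of maximal ideals. We do this three times, obtaining determinants~$\Delta_1$, $\Delta_2$, $\Delta_3$. We first ensure that $\Delta_1\neq0$. We then ensure that~$\Delta_2$ is nonzero at one closed point of each irreducible component of $\Delta_1=0$. Finally, we ensure that~$\Delta_3$ is nonzero at the finitely many common zeros of~$\Delta_1$ and~$\Delta_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extend}]
Let~$x$ be a primitive solution modulo~$h$. Write $q(x)=f+hc_0$ and choose~$w$ with $b(x,w)\equiv1\bmod h$. Then $x-hc_0w$ is a primitive solution modulo~$h^2$. The existence of a primitive solution thus depends only on the set of irreducible factors of the modulus. By induction, we may assume that~$h'$ is an irreducible element~$\pi$ which does not divide~$h$.

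By Lemma~\ref{lem:few}, there is a submodule $L_0\subseteq L$ of local rank at least~$4$ which contains~$x$ and~$w$ and is generated by~$14$ elements. Let~$K$ be the fraction field of $\Z[t]/(\pi)$. On the orthogonal of~$L_0$ in $L\otimes K$, the form~$q$ has rank at least~$6$ and is indefinite at every real place of~$K$. This space therefore contains a hyperbolic plane: apply the Hasse--Minkowski theorem if~$K$ is a number field, and the $C_2$ property if $K=\F_p(t)$. After clearing denominators, we obtain $v,v'\in L$ such that
\[
q(v)\equiv q(v')\equiv0,\qquad b(v,L_0)\equiv b(v',L_0)\equiv0,\qquad c:=b(v,v')\not\equiv0\pmod\pi.
\]

The ring $F=\Z[t]/(\pi,c^2h^2)$ is finite. We claim that some $x'\in x+hL_0$ is a primitive solution in $L_0\otimes F$. By the Chinese remainder theorem, we may treat each local factor of~$F$ separately. If~$h$ is not invertible in it, we take $x'=x+hsw$, where~$s$ solves
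\[
c_0+s\,b(x,w)+hs^2q(w)=0.
\]
Such an~$s$ exists by Hensel's lemma. If~$h$ is invertible, the condition $x'\in x+hL_0$ is no constraint. A form of rank at least~$4$ over a finite field contains a hyperbolic plane, so that there is a primitive solution over the residue field, and it lifts by Hensel's lemma. This proves the claim.

Write $f-q(x')\equiv c^2h^2c_1\bmod\pi$ and set
\[
x''=x'+chv+hc_1v'.
\]
Then $q(x'')\equiv f$ modulo~$\pi$ and $x''\in x+hL$. Hence $q(x'')\equiv f$ modulo~$h\pi$. It remains to check that $b(x'',L)$ is not contained in a maximal ideal~$\mathfrak m$ containing~$h\pi$. This is clear if $h\in\mathfrak m$. If~$\pi$ and~$c$ belong to~$\mathfrak m$, it follows from the congruence $b(x'',-)\equiv b(x',-)\bmod\pi$ on~$L_0$. In the remaining case, it follows from $b(x'',v')\equiv c^2h\bmod\pi$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\subsection{Preliminaries}

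The capacity hypothesis enters through the following classical theorem on approximation by integral polynomials, due to Fekete and, for intervals, to Hewitt and Zuckerman (see~\cite{ferguson}).

\begin{thm}
\label{th:fekete}
Let $E\subset\R$ be compact of capacity less than~$1$. A continuous function $E\to\R$ is a uniform limit of elements of~$\Z[t]$ if and only if it agrees with an element of~$\Z[t]$ at the roots of~$u_E$.
\end{thm}

The next lemma provides the rotation described in~\S\ref{sec:intro}.

\begin{lem}
\label{lem:pell}
Let $B\in3\Z[t]$. For every $k\geq0$, there exist $X\in\Z[t]$ and $Y\in3^k\Z[t]$ such that $(1-B)X^2+BY^2=1$.
\end{lem}

\begin{proof}
Let $A=1-B$ and $n=3^k$. As~$n$ is odd, the binomial formula gives
\[
\big(\sqrt A\pm\sqrt{-B}\big)^n=X\sqrt A\pm Y\sqrt{-B},\qquad Y=\sum_{j=0}^{(n-1)/2}\binom n{2j+1}A^{\frac{n-1}2-j}(-B)^j,
\]
with $X\in\Z[t]$. Multiplying these two identities yields $AX^2+BY^2=1$. The $3$-adic valuation of $\binom n{2j+1}$ is at least $k-v_3(2j+1)\geq k-j$, and~$3^j$ divides~$B^j$. Hence~$3^k$ divides~$Y$.
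\end{proof}

We now adopt the notation and the hypotheses of Theorem~\ref{th:main}, and write $M=\Z[t]^N$ and $u=u_E$. We may assume that $f\neq0$.

\begin{lem}
\label{lem:infinity}
The quadratic module $M\otimes\Q$ extends to a quadratic bundle~$\sE$ on~$\PP^1_\Q$ such that $\ind^\pm(q_\infty)\geq150$.
\end{lem}

\begin{proof}
Diagonalise~$q$ over~$\Q(t)$. Among the nonzero diagonal entries, let~$n_0^\pm$ (resp.~$n_1^\pm$) count those of even (resp.~odd) degree whose leading coefficient has sign~$\pm$. Applying~(i) as $\tau\to+\infty$ and as $\tau\to-\infty$, we see that each of the four sums $n_0^\pm+n_1^\pm$ is at least~$300$. Hence $\min(n_e^+,n_e^-)\geq150$ for some $e\in\{0,1\}$. Rescale the basis vectors by powers of~$t$ so that every nonzero entry has degree~$e$ or $e-1$. The lattice which they span over the local ring at~$\infty$ defines the required extension $q:\sE\to\sO(e)$.
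\end{proof}

\subsection{Construction of $M_0$ and choice of $m$}

By~(ii), the polynomial~$f$ has no zero on~$E$. By~(i), (iii) and Proposition~\ref{prop:extend}, there is therefore a primitive solution $z_0\in M$ modulo~$uf$. Choose $w\in M$ with $b(z_0,w)\equiv1\bmod uf$. By Lemma~\ref{lem:few}, there is a submodule $M_0\subseteq M$ of local rank at least~$34$ which contains~$z_0$ and~$w$ and is generated by~$104$ elements.

Let $L\subseteq M$ be the orthogonal of~$M_0$. It determines a subbundle of~$\sE$ of corank at most~$104$. On this subbundle, the form~$q$ has rank at least $300-208=92$ at every point of~$\PP^1(\CC)$. It satisfies $\ind^\pm(q_\tau)\geq150-104=46$ for $\tau\in\PP^1(\R)\setminus E$, and $\ind^+(f(\tau)q_\tau)\geq196$ for $\tau\in E$.

Theorem~\ref{th:multiples} thus applies to~$L$. Let~$m$ be the integer which it provides. After replacing~$m$ with~$3m$, we may assume that~$3$ divides~$m$.

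\subsection{Construction of $z$}

The element~$z_0$ is a primitive solution modulo~$uf$ in the module~$M_0$. Applying Proposition~\ref{prop:extend} to~$M_0$, with $h=uf$ and $h'=mu$, we obtain $z_1\in M_0$ and $C\in\Z[t]$ such that
\[
q(z_1)=(1+mu^2C)f.
\]
For $c\in\Z[t]$, the vector $z=(1-mu^2c)z_1\in M_0$ satisfies
\begin{equation}
\label{eq:z}
q(z)=(1-B)f,\qquad\text{where }B=mu^2\Phi(c)
\end{equation}
and $\Phi(c)=(2c-mu^2c^2)(1+mu^2C)-C$.

\begin{lem}
There exists $c\in\Z[t]$ such that~$\Phi(c)$ is positive on~$E$.
\end{lem}

\begin{proof}
Choose a positive integer~$n$ such that $2n>C$ on~$E$. The continuous function $c_*=n/(1+mnu^2)$ satisfies
\[
\Phi(c_*)=\frac{2n+mn^2u^2-C}{(1+mnu^2)^2},
\]
which is positive on~$E$. Moreover, it takes the value~$n$ at every root of~$u$. By Theorem~\ref{th:fekete}, it is a uniform limit on~$E$ of elements of~$\Z[t]$. Any close enough approximation has the required property.
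\end{proof}

We fix such a polynomial~$c$, together with the corresponding~$z$ and~$B$.

\subsection{Construction of $x$}

The polynomial $g=m\Phi(c)f$ belongs to~$m\Z[t]$ and has the same sign as~$f$ at every point of~$E$. By Theorem~\ref{th:multiples} and by the choice of~$m$, there exist $k\geq0$ and $y\in L$ such that $q(y)=9^kg$. Note that $u^2g=Bf$.

As~$B$ is divisible by~$3$, Lemma~\ref{lem:pell} provides $X\in\Z[t]$ and $Y\in3^k\Z[t]$ such that $(1-B)X^2+BY^2=1$. The vector
\[
x=Xz+3^{-k}Yu\,y
\]
then belongs to~$\Z[t]^N$. Since $z\in M_0$ and $y\in L$ are orthogonal, we conclude from~\eqref{eq:z} that
\[
q(x)=X^2(1-B)f+Y^2u^2g=\big((1-B)X^2+BY^2\big)f=f.
\]
This completes the proof of Theorem~\ref{th:main}.\qed

\end{document}
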